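\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\title[Fibrations of hyperk\"ahler varieties]
{Fibrations of hyperk\"ahler varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J42, 14G17, 14D06.}
\keywords{Lagrangian fibration, generic smoothness, wild ramification}
\newcommand{\red}{{\operatorname{red}}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\dR}{{\rm dR}}
\newcommand{\cris}{{\rm cris}}
\newcommand{\MO}{\mathcal{O}}
\newcommand{\MB}{\mathcal{B}}
\newcommand{\MG}{\mathcal{G}}
\newcommand{\MK}{\mathcal{K}}
\newcommand{\MX}{\mathcal{X}}
\newcommand{\MY}{\mathcal{Y}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
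\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}

\begin{document}

\begin{abstract}
Let $X$ be a hyperk\"ahler variety of dimension $2n$ in characteristic $p\geq 5$,
by which we mean a smooth reduction of an irreducible symplectic variety with $b_2\geq 5$
whose symplectic form and second cohomology do not degenerate.
We prove Matsushita's theorem for $X$:
every nontrivial fibration of $X$ has a base of dimension $n$,
and its general fibers are Lagrangian abelian varieties.
The fibration is not assumed to be separable or to lift to characteristic zero.
The bound on $p$ is optimal and does not depend on $n$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $X$ be a complex projective irreducible symplectic manifold of dimension $2n$,
and let $f:X\to B$ be a fibration with $0<\dim B<2n$.
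Matsushita \cite{Mat} proved that $\dim B=n$ and that
the general fibers of $f$ are Lagrangian abelian varieties.
We ask whether this remains true over an algebraically closed field $k$ of characteristic $p>0$.
The obstacle is the failure of generic smoothness:
a priori, all the fibers could be singular, or even non-reduced.
For K3 surfaces, Tate's theorem \cite{Tate} excludes this when $p\geq 5$.
We prove that the same bound works in every dimension, for the following class of varieties.

\begin{dfn}\label{def-hk}
A smooth projective variety $X$ over $k$ is {\em hyperk\"ahler} if it has the following properties.
\begin{enumerate}
\item[(H1)] $X$ is the closed fiber of a smooth projective scheme over a finite extension of $W(k)$
whose geometric generic fiber is irreducible symplectic with $b_2\geq 5$.
\item[(H2)] For $i+j\leq 2$, the two fibers have the same Hodge numbers $h^{i,j}$.
\item[(H3)] A generator $\sigma$ of $H^0(X,\Omega^2_X)$ is everywhere nondegenerate, and the pairing
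$H^1(X,T_X)\times H^1(X,\Omega^1_X)\to H^2(X,\MO_X)$ is perfect.
\end{enumerate}
\end{dfn}

In characteristic zero, the pairing in (H3) is the Beauville--Bogomolov form on $H^{1,1}$.
Thus an irreducible symplectic variety with $b_2\geq 5$ over a number field
has hyperk\"ahler reduction at almost all primes.
Every K3 surface over $k$ is hyperk\"ahler.
Conditions of the same kind are used in \cite{Yang} and \cite{FHL}.

\begin{thm}[Main theorem, Theorem~\ref{main}]\label{0main}
Let $X$ be a hyperk\"ahler variety of dimension $2n$
over an algebraically closed field of characteristic $p\geq 5$.
Let $f:X\to B$ be a fibration with $0<\dim B<2n$.
Then $\dim B=n$, a general fiber of $f$ is an abelian variety, and $\sigma$ restricts to zero on it.
\end{thm}

\begin{rem}
Fibers are taken scheme-theoretically, so the theorem asserts that $f$ is generically smooth.
It fails for $p=2$ and $p=3$, where quasi-elliptic K3 surfaces exist.
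\end{rem}

We deduce Theorem~\ref{0main} from a result on arbitrary smooth reductions,
in which nothing is assumed about Hodge numbers.

\begin{thm}[Theorem~\ref{reduction}]\label{0reduction}
Let $R$ be a finite extension of $W(k)$, where $p\geq 5$.
Let $\MX$ be a smooth projective $R$-scheme whose geometric generic fiber is
irreducible symplectic of dimension $2n$.
Let $g:\MX\to\MB$ be a fibration over $R$ which is a Lagrangian fibration on the generic fiber.
If $(p,n)$ is $(5,2)$ or $(7,3)$, assume that $\MX/R$ carries a nondegenerate $2$-form.
Then the general fibers of the Stein factorization of $g_k:\MX_k\to\MB_k$ are abelian varieties.
\end{thm}

\begin{rem}
The morphism $g_k$ itself can be inseparable for every $p\geq 5$ (Example~\ref{ex-insep}).
Hence the proof has to allow non-reduced fibers throughout.
\end{rem}

\begin{rem}
The proof of Theorem~\ref{0main} uses the hyperk\"ahler SYZ conjecture over $\mathbb C$,
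which is proved in the recent preprints \cite{EM} and \cite{OAI}
and was established earlier for all known deformation types.
Theorem~\ref{0reduction} does not use it.
We make no claim about symplectic varieties which do not lift to characteristic zero.
\end{rem}

\medskip
\textbf{Outline of the proof:}
We first choose a new lift of $X$, adapted to $f$, to which the line bundle defining $f$ extends
(Section~\ref{s-lift}).
This puts us in the situation of Theorem~\ref{0reduction}.

Let $V$ be the first $\ell$-adic cohomology of the geometric generic fiber of $g$.
The divisor $\MB_k\subset\MB$ has a geometric decomposition group $D$ and inertia group $I$,
and $I$ acts on $V$ through a finite $p$-group.
This action is trivial if $p>2n+1$ (cf. \cite[Section~2]{ST}), but we need a bound independent of $n$.
Since $\MX$ is smooth over $R$, a general fiber of $g_k$ has cohomology $(\bigwedge^{*}V)^I$.
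The decomposition theorem in characteristic $p$ then shows that
every $D$-invariant class in $\bigwedge^{*}V$ comes from $\MX$.
By a theorem of Shen--Yin and Voisin, such a class is a polynomial in the polarization.
On the other hand, if $I$ acts nontrivially and $p\geq 5$,
then squaring characters produces a $D$-invariant class in $\bigwedge^4V$
which is not of this form, apart from two exceptional cases (Section~\ref{s-monodromy}).

In Section~\ref{s-reduction}, we compare $\MX$ with a model on which a semi-abelian scheme acts.
If $I$ acts trivially, then the two models coincide.
In the exceptional cases, the comparison contradicts the nondegeneracy of $\sigma$.

\medskip
\textbf{Related results:}
Triviality of the canonical class alone does not suffice for Theorem~\ref{0main}.
Wang--Zhang \cite{WZ} prove that regular surfaces with nef anti-canonical divisor
are geometrically integral for $p\geq 7$.
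They also construct regular surfaces with $K\equiv 0$ which are geometrically non-reduced for $p=5$,
and geometrically non-normal for $p=5,7$.
For general results on singularities of general fibers, see Patakfalvi--Waldron \cite{PW}.
Tanaka \cite{Tanaka} shows that a $K$-trivial variety which is normal but not geometrically normal is uniruled.
We use this in Proposition~\ref{semistable}.

The model in Lemma~\ref{model} adapts a construction of Liu--Lorenzini--Raynaud \cite[Section~8]{LLR}
for torsors under abelian varieties with good reduction.
Section~\ref{s-lift} follows the method used for K3 surfaces by
Deligne \cite{Deligne}, Ogus \cite{Ogus} and Lieblich--Olsson \cite[Appendix~A]{LO}.
See \cite{Yang} for the deformation theory of varieties of $K3^{[n]}$-type.

\section{Preliminaries}

\subsection{Notation}

Throughout, $k$ is an algebraically closed field of characteristic $p\geq 5$, and $W:=W(k)$.
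A {\em finite extension} of $W$ is the ring of integers $R$ in a finite extension $Q$ of $W[1/p]$.
We write $\pi$ for a uniformizer of $R$, and $\overline R$ for the integral closure of $R$ in $\overline Q$.
To {\em enlarge} $R$ means to replace it by a finite extension and to base change all the data.

A {\em fibration} is a morphism $f:X\to B$ of projective schemes with $f_*\MO_X=\MO_B$.
A smooth projective variety over an algebraically closed field of characteristic zero is
{\em irreducible symplectic} if it is simply connected and
$H^0(\Omega^2)$ is spanned by a nondegenerate form.
Results over $\mathbb C$ are applied over $\overline Q$ by the Lefschetz principle.

We write $H^i(-)$ for \'etale cohomology with coefficients in $\overline{\Q}_{\ell}$, where $\ell:=3$.
Its dimension is $b_i$, and $e:=\sum(-1)^ib_i$.

\subsection{Known results in characteristic zero}

\begin{thm}\label{char0}
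Let $X$ be a smooth complex projective variety of dimension $2n$ with $H^1(X,\MO_X)=0$,
such that $H^0(X,\Omega_X^2)$ is spanned by a nondegenerate form.
\begin{enumerate}
\item $X$ is irreducible symplectic.
\item A nef line bundle $L$ with $L^{2n}=0$ and $c_1(L)\neq 0$ is semi-ample.
\item If $f:X\to B$ is a fibration with $0<\dim B<2n$,
then $\dim B=n$ and a general fiber $P$ is a Lagrangian abelian variety.
\item In {\rm (3)}, the image of $H^{2i}(X,\Q)\to H^{2i}(P,\Q)$ is spanned by $\theta^i$,
where $\theta$ is the restriction of an ample class on $X$.
\end{enumerate}
\end{thm}

\begin{proof}
For (1), see \cite{Schwald}.
For (2), see \cite[Theorem~1.1]{EM} or \cite[Theorem~1.1]{OAI}.
For (3), see \cite{Mat}.
For (4), see \cite[Theorem~0.4]{SY} and Voisin's appendix to that paper.
\end{proof}

\subsection{Known results in positive and mixed characteristic}

\begin{thm}[{\cite[Lemma~2.2 and Theorem~5.4]{Tanaka}}]\label{tanaka}
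Let $F$ be a normal projective variety over a field $K'$ of characteristic $p$ with $H^0(F,\MO_F)=K'$.
Let $F^N$ be the normalization of $(F\otimes_{K'}\overline{K'})_{\red}$.
Then $F^N\to F\otimes_{K'}\overline{K'}$ is a universal homeomorphism.
If $K_F\sim 0$ and $F$ is not geometrically normal, then $F^N$ is uniruled.
\end{thm}

\begin{thm}[{\cite[Theorem~1.2]{Wit}}]\label{witaszek}
A line bundle on a proper $R$-scheme is semi-ample if it is semi-ample on both fibers.
\end{thm}

Let $S\supset R$ be a discrete valuation ring which dominates $R$
and whose residue field is finitely generated over $k$.
We call $S$ {\em weakly unramified} if $\pi$ is a uniformizer of $S$.
In that case, for every finite extension $R'$ of $R$,
the ring $S\otimes_RR'$ is a discrete valuation ring, weakly unramified over $R'$, with the same residue field.
This follows from Eisenstein's criterion.

\begin{thm}[\cite{Epp}]\label{epp}
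For any $S$ as above, there is a finite extension $R'$ of $R$ such that
the localizations of the normalization of $S\otimes_RR'$ at its maximal ideals are weakly unramified over $R'$.
\end{thm}

We also need the following fact on Chern classes (cf. \cite[Section~1]{Ogus}).

\begin{lem}\label{chern}
Let $Y$ be a smooth proper variety over an algebraically closed field of characteristic $p$.
Suppose that every global $1$-form is closed and that $H^1_{\dR}(Y)\to H^1(Y,\MO_Y)$ is surjective.
Then both maps
$$\Pic(Y)/p\xrightarrow{d\log}H^1(Y,\Omega^1_{Y,{\rm cl}})\to H^2_{\dR}(Y)$$
are injective.
\end{lem}

\begin{proof}
Let $C$ be the Cartier operator.
In the \'etale topology we have the exact sequence
$$0\to\MO_Y^{\times}/p\to\Omega^1_{Y,{\rm cl}}\xrightarrow{1-C}\Omega^1_Y\to 0.$$
The group $\Pic(Y)/p$ injects into $H^1(Y,\MO_Y^{\times}/p)$,
and $1-C$ is surjective on the finite dimensional space $H^0(Y,\Omega^1_Y)$.
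Hence the first map is injective.
The second one is the composite
$H^1(\Omega^1_{Y,{\rm cl}})\to H^2(\Omega_Y^{\geq 1})\to H^2_{\dR}(Y)$.
Here the left arrow is always injective, and the right arrow is injective by the assumption on $H^1_{\dR}(Y)$.
\end{proof}

\section{Wild monodromy along the closed fiber}\label{s-monodromy}

The goal of this section is Proposition~\ref{dichotomy}.
The following notation is in force in Sections~\ref{s-monodromy} and \ref{s-reduction}.

\begin{nota}\label{setting}
Let $\MX$ be a smooth projective $R$-scheme such that $\MX_{\overline Q}$ is
irreducible symplectic of dimension $2n$.
Let $g:\MX\to\MB$ be a fibration over $R$ with $0<\dim\MB_Q<2n$.
Put $X:=\MX_k$, and let $X\xrightarrow{f}B\to\MB_k$ be the Stein factorization of $g_k$.
By Theorem~\ref{char0}(3), we have $\dim B=n$.
The sheaf $\omega_{\MX/R}$ is trivial, because it is trivial on $\MX_Q$ and $X$ is a principal prime divisor.

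Let $\MO$ be the local ring of $\MB$ at the generic point of $\MB_k$,
with fraction field $\MK$ and residue field $K$.
It is a discrete valuation ring.
It is weakly unramified, since it is dominated by the local ring $S$ of $\MX$ at the generic point of $X$.
Let $P$ and $F$ be the generic and the closed fiber of $\MX_{\MO}:=\MX\times_{\MB}\Spec\MO$.
Then $P$ is a torsor under an abelian variety $A$ over $\MK$, and $F$ is the generic fiber of $f$.
The field $K':=H^0(F,\MO_F)=k(B)$ is purely inseparable over $K$,
as $g$ has geometrically connected fibers.
Put
$$\overline P:=P\otimes_{\MK}\overline{\MK},\qquad
\overline F:=F\otimes_{K'}\overline K,\qquad V:=H^1(\overline P).$$

The ring $\MO\otimes_R\overline R$ is a valuation ring with value group $\Q$ and residue field $K$.
Let $I\subset D\subset\Gal(\overline{\MK}/\MK\overline Q)$ be the inertia and the decomposition group
of an extension of this valuation.
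Then $D/I=\Gal(K^{\rm sep}/K)$, and $I$ is a pro-$p$ group because the value group is divisible.
Hence the image $\overline I$ of $I$ in $GL(V)$ is a finite $p$-group, and it acts faithfully on $A[\ell]$.
\end{nota}

\begin{lem}\label{cohomology}
The following hold.
\begin{enumerate}
\item There is a $D$-equivariant isomorphism $H^i(\overline F)\simeq(\bigwedge^iV)^I$.
\item $(\bigwedge^{2i}V)^D$ is spanned by $\theta^i$,
where $\theta\in\bigwedge^2V$ is the class of an ample line bundle on $\MX$.
\end{enumerate}
\end{lem}

\begin{proof}
(1)
Let $\MX^{\rm sh}$ be the base change of $\MX_{\MO}$ to the strict henselization of $\MO\otimes_R\overline R$.
Let
$$j:P\otimes_{\MK}\overline{\MK}^{I}\hookrightarrow\MX^{\rm sh}$$
be the inclusion of the open set where $p$ is invertible.
The scheme $\MX^{\rm sh}$ is a limit of smooth $\overline R$-schemes.
By smooth base change, $Rj_*(\Z/\ell^m)=\Z/\ell^m$.
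Together with proper base change, this gives
$$H^i(\overline F,\Z/\ell^m)\simeq H^i(\MX^{\rm sh},\Z/\ell^m)
\simeq H^i(P\otimes_{\MK}\overline{\MK}^{I},\Z/\ell^m).$$
Since $I$ is pro-$p$, the last group is $H^i(\overline P,\Z/\ell^m)^I$.
Now pass to the limit over $m$.

(2)
All the maps in (1) are pull-backs.
Thus, under the isomorphism $H^i(X)\simeq H^i(\MX_{\overline Q})$,
restriction to $\overline F$ corresponds to restriction to $\overline P$.
By Theorem~\ref{char0}(4), it remains to prove that $H^i(X)\to H^i(\overline F)^{D/I}$ is surjective.

Choose a smooth dense open set $U\subset B$ on which all the sheaves
$\mathcal H^i:=R^if_*\overline{\Q}_{\ell}|_U$ are lisse.
Since $X$ is smooth and projective, the decomposition theorem
\cite[5.3.8, 5.4.5 and Section~6.1]{BBD} applies to $f$.
It shows that the intermediate extension of $\mathcal H^i$, placed so as to start in degree $i$,
is a direct summand of $Rf_*\overline{\Q}_{\ell}$.
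The hypercohomology of this summand in degree $i$ is
$H^0(U,\mathcal H^i)=H^i(\overline F)^{D/I}$, as required.
\end{proof}

The hypothesis $p\geq 5$ enters through the next lemma, in the form $2\not\equiv\pm1\pmod p$.

\begin{lem}\label{group}
Let $V$ be a vector space of dimension $2n$ over an algebraically closed field of characteristic zero,
and let $\theta\in\bigwedge^2V$ be nondegenerate.
Let $\Gamma\subset GL(V)$ be a subgroup such that
$(\bigwedge^2V)^{\Gamma}$ and $(\bigwedge^4V)^{\Gamma}$ are spanned by $\theta$ and $\theta^2$, respectively.
Let $\Delta\neq 1$ be a finite normal $p$-subgroup of $\Gamma$ whose elements have rational traces.
Then $(p,n)$ is $(5,2)$ or $(7,3)$, the group $\Delta$ has order $p$,
and $V$ is the direct sum of its $p-1$ nontrivial characters.
\end{lem}

\begin{proof}
Let $C\neq 1$ be the $p$-torsion subgroup of the center of $\Delta$. It is normal in $\Gamma$.
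Write $V=\bigoplus V_{\chi}$, where $\chi$ runs over the characters of $C$.
By the rationality of traces, $\dim V_{\chi^a}=\dim V_{\chi}$ whenever $p\nmid a$.
Let $\Pi$ be the set of pairs $s=\{\chi,\chi^{-1}\}$ with $\chi\neq 1$ and $V_{\chi}\neq 0$,
and put $V_s:=V_{\chi}\oplus V_{\chi^{-1}}$.
Since $\theta$ is $C$-invariant, we have
$$\theta=\theta_0+\sum_{s\in\Pi}\theta_s$$
with nondegenerate $\theta_0\in\bigwedge^2(V^C)$ and $\theta_s\in\bigwedge^2V_s$.
The class $\theta_0$ is $\Gamma$-invariant and $\Pi\neq\emptyset$.
Hence $\theta_0=0$, that is, $V^C=0$.

Squaring of characters induces a permutation $s\mapsto s'$ of $\Pi$.
It commutes with the action of $\Gamma$, and it has no fixed point because $p\geq 5$.
Therefore
$$\gamma:=\sum_{s\in\Pi}\theta_s\wedge\theta_{s'}$$
is $\Gamma$-invariant.
For distinct unordered pairs $\{s,t\}$, with $s=t$ allowed,
the products $\theta_s\wedge\theta_t$ lie in distinct summands of $\bigwedge^4(\bigoplus V_s)$.
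They are nonzero when $s\neq t$.
Thus $\gamma\neq 0$, and $\gamma$ is a nonzero multiple of $\theta^2=\sum_{s,t}\theta_s\wedge\theta_t$.
Comparing the summands, we find:
\begin{itemize}
\item $\theta_s^2=0$ for every $s$. Hence $\dim V_s=2$ and $|\Pi|=n$.
\item If $s\neq t$, then $t=s'$ or $s=t'$. Hence $\binom n2\leq n$, that is, $n\leq 3$.
\end{itemize}
The second property also shows that all the characters occurring in $V$ are powers of a single one.
So $C$ has order $p$, each of its nontrivial characters occurs exactly once, and $2n=p-1$.

Finally, $\Delta$ preserves each line $V_{\chi}$, so it is abelian.
It is cyclic because its $p$-torsion subgroup is $C$.
A faithful representation of $\Z/p^2$ with rational traces has dimension at least $p(p-1)$.
Hence $\Delta=C$.
\end{proof}

\begin{prop}\label{dichotomy}
After enlarging $R$, one of the following holds.
\begin{enumerate}
\item[(a)] $A$ has semi-abelian reduction over $\MO$, and $b_1(\overline F)=2n$.
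\item[(b)] $(p,n)$ is $(5,2)$ or $(7,3)$, and we have $|\overline I|=p$, $V^I=0$ and $e(\overline F)=p-1$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that $\overline I=1$.
Then $A[\ell]$ is unramified over $\MO\otimes_R\overline R$, hence over $\MO$ after enlarging $R$.
Raynaud's criterion \cite[Expos\'e~IX, 4.7]{SGA7} and Lemma~\ref{cohomology}(1) give (a).

Suppose that $\overline I\neq 1$.
Elements of the inertia group have integral traces on $V$ \cite[Expos\'e~IX, 4.3]{SGA7}.
By Lemma~\ref{cohomology}(2), we can apply Lemma~\ref{group} to the images of $D$ and $I$ in $GL(V)$.
In particular, $\det(1-\gamma\,|\,V)=p$ for every $\gamma\in\overline I\setminus\{1\}$.
Lemma~\ref{cohomology}(1) now gives
$$e(\overline F)=\frac1p\sum_{\gamma\in\overline I}\det(1-\gamma\,|\,V)=p-1,$$
and (b) holds.
\end{proof}

\section{Reduction of Lagrangian fibrations}\label{s-reduction}

We now prove Theorem~\ref{0reduction}.
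Both cases of Proposition~\ref{dichotomy} are treated with the same auxiliary model.

\subsection{A homogeneous model}\label{ss-model}

Let $\MK_1/\MK$ be a finite Galois extension over which $A$ has semi-abelian reduction at the places above $\MO$.
Choose a discrete valuation ring $S_1$ of the function field $\MK_1(P)$ lying over $S$,
and put $\MO_1:=S_1\cap\MK_1$.
Whenever we enlarge $R$, we replace $\MK_1$ by its compositum with the new field $Q$.
By Theorem~\ref{epp}, we may assume that $S_1$, and hence $\MO_1$, is weakly unramified.
Let $E$ be the residue field of $S_1$, and let $J$ be the inertia group of $S_1$ over $S$.
Since the ramification index is one, $|J|$ is the inseparable degree of $E/k(X)$.
Further enlargements of $R$ change neither $E$ nor $J$.

Let $\MG$ be the identity component of the N\'eron model of $A_{\MK_1}$ over $\MO_1$,
and let $G$ be its closed fiber.
The group $J$ is contained in the inertia group of $\MO_1$ over $\MO$,
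so it acts on $G$ by automorphisms over the residue field.

The class of the torsor $P$ is killed by some integer $N>0$.
Hence there is a finite $\MK$-morphism $\nu:P\to A$ with
$$\nu(a+x)=Na+\nu(x).$$
We view $\nu$ as a point $\xi\in A(\MK(P))\subset A(\MK_1(P))$.
The N\'eron model of $A$ over $S_1$ has a finite component group,
and its identity component is $\MG\otimes_{\MO_1}S_1$ \cite[7.4, Corollary~4]{BLR}.
After replacing $N$ and $\nu$ by multiples, we may therefore assume that $\xi\in\MG(S_1)$.

Let $\nu:\MY\to\MG$ be the normalization of $\MG$ in $\MK_1(P)$.
This morphism is finite, and the generic fiber of $\MY$ over $\MO_1$ is $P_{\MK_1}$.
Let $Y$ be the closed fiber.
By Theorem~\ref{epp} again, we may assume that $Y$ is generically reduced.
The point $\xi$ lifts to a birational morphism $\Spec S_1\to\MY$.
Let $z\in Y$ be the image of the closed point, so that $K\subset k(z)\subset E$.

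\begin{lem}\label{model}
The following hold.
\begin{enumerate}
\item The action of $A$ on $P$ extends to an action of $\MG$ on $\MY$,
and all the geometric orbits in $Y$ have dimension $n$.
\item $Y$ is regular, and $\MY$ is essentially smooth over $R$.
\item For every $\omega\in H^0(\MX,\Omega^i_{\MX/R})$,
the image of $\omega$ in $\Omega^i_{E/k}$ comes from $\Omega^i_{k(z)/k}$.
\item $\nu(z)$ lies in the fixed subgroup $G^J$.
\end{enumerate}
\end{lem}

\begin{proof}
(1)
The scheme $\MG\times_{\MO_1}\MY$ is normal and $\nu$ is finite.
So the morphism $(a,y)\mapsto Na+\nu(y)$ to $\MG$, which lifts to $\MY$ on the generic fiber, lifts everywhere.
Since $G$ is semi-abelian, multiplication by $N$ is surjective on $G$.
Thus $\nu$ maps every geometric orbit onto $G$.

(2)
Let $y\in Y$.
By (1), some point of $G\times Y$ maps to $y$ under the projection
and to a generic point of $Y$ under the action.
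Both morphisms are smooth, and $Y$ is regular at its generic points.
Hence $Y$ is regular at $y$.
Now $\MY$ is flat and essentially of finite type over $R$,
and its fibers are regular schemes over perfect fields.

(3)
Since $\MX$ is proper over $R$, the rational map $\MY\dashrightarrow\MX$
is defined outside a closed subset of codimension at least two.
By (2), $\MY$ is regular and $\Omega^i_{\MY/R}$ is locally free.
So the pull-back of $\omega$ extends to a form $\omega_{\MY}$ on $\MY$.
The forms $\omega$ and $\omega_{\MY}$ have the same image in the free module $\Omega^i_{S_1/R}$,
because they agree at the generic point.
Reducing modulo $\pi$, we get (3).

(4)
The morphism $\xi:\Spec S_1\to\MG$ is $J$-equivariant, since $\xi$ is defined over $\MK(P)$.
The claim follows because $J$ acts trivially on $E$.
\end{proof}

\subsection{Smoothness of general fibers}

\begin{prop}\label{semistable}
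Assume case {\rm (a)} of Proposition~\ref{dichotomy}, and take $\MK_1=\MK$ in Subsection~\ref{ss-model}.
Then $\MG$ is an abelian scheme, $\MY\simeq\MX_{\MO}$, and $\overline F$ is an abelian variety.
\end{prop}

\begin{proof}
Here $S_1=S$ and $E=k(X)$.
Apply Lemma~\ref{model}(3) to a generator of $\omega_{\MX/R}$.
It shows that $\Omega^{2n}_{k(z)/k}\neq 0$, so $k(z)$ has transcendence degree $2n$ over $k$.
Hence $z$ is the generic point of a connected component $Y'$ of $Y$.
The discrete valuation ring $\MO_{\MY,z}$ is dominated by $S$ and has the same fraction field, so it equals $S$.
Thus $Y'$ is birational to $F$.
Being normal, $Y'$ is a variety over $K'$.

The scheme
$$\overline Y:=(Y'\otimes_K\overline K)_{\red}=(Y'\otimes_{K'}\overline K)_{\red}$$
is irreducible.
By Lemma~\ref{model}(1), it is a single orbit,
hence isomorphic to the quotient of $G_{\overline K}$ by a finite subgroup scheme.
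It is birational to the normalization $F^N$ of $\overline F_{\red}$.
By Theorem~\ref{tanaka}, $b_1(F^N)=b_1(\overline F)=2n$.
So the Albanese variety of the normal projective variety $F^N$ has dimension $n$.
A rational map from a semi-abelian variety to an abelian variety is a homomorphism up to translation.
Therefore $G_{\overline K}$ surjects onto an abelian variety of dimension $n$.
It follows that $G$ and $\overline Y$ are abelian varieties, and that $\MG$ is an abelian scheme.
Then $\MY$ is proper over $\MO$, and $Y=Y'$ by Zariski's connectedness theorem.

Since $F^N$ is not uniruled and $K_F\sim 0$,
Theorem~\ref{tanaka} shows that $F$ is geometrically normal over $K'$.
Thus the Cohen--Macaulay scheme $Y\otimes_{K'}\overline K$ is generically reduced, hence reduced.
In other words, it is the abelian variety $\overline Y$.

The regular schemes $\MY$ and $\MX_{\MO}$ are isomorphic in codimension one.
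Let $H$ be an ample line bundle on $\MX_{\MO}$, and let $H'$ be the corresponding line bundle on $\MY$.
Since $H'$ is ample on $P$, it is big on $Y$ by semicontinuity.
A big line bundle on an abelian variety is ample.
Hence $H'$ is ample on $\MY$.
The section rings of $H$ and $H'$ coincide, so $\MY\simeq\MX_{\MO}$.
\end{proof}

\begin{prop}\label{exceptional}
If there is a nondegenerate form $\sigma\in H^0(\MX,\Omega^2_{\MX/R})$,
then case {\rm (b)} of Proposition~\ref{dichotomy} does not occur.
\end{prop}

\begin{proof}
Suppose that (b) holds.
Take $\MK_1=\MK(A[\ell])$ in Subsection~\ref{ss-model}, which is allowed by Raynaud's criterion.
Since $\MO_1$ is weakly unramified, its inertia group over $\MO$ is unchanged by passing to $\overline R$.
We may thus identify this group with $\overline I$, and then $J\subset\overline I$.
We reach a contradiction in three steps.

\medskip
\textbf{Step 1:} $J=\overline I$.

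Otherwise $J=1$.
By purity of the branch locus, the normalization of $\MX_{\MO}$ in $\MK_1(P)$ is then \'etale over $\MX_{\MO}$.
A connected component of its pull-back to $\MX^{\rm sh}$ is a finite \'etale cover of degree $p$
with generic fiber $P\otimes_{\MK}\overline{\MK}^{I'}$, where $I'$ is the kernel of $I\to\overline I$.
Let $\overline F{}'\to\overline F$ be the induced cover.
The proof of Lemma~\ref{cohomology}(1) gives $H^i(\overline F{}')\simeq\bigwedge^iV$.
The Euler characteristic of proper schemes is multiplicative in finite \'etale covers.
Hence $0=e(\overline F{}')=p\,e(\overline F)$, which contradicts $e(\overline F)=p-1$.

\medskip
\textbf{Step 2:} $(p,n)=(5,2)$.

The $\ell$-adic Tate module of $G$ embeds $I$-equivariantly into that of $A$.
Since $V^I=0$, Step~1 shows that $G^J$ is finite.
By Lemma~\ref{model}(4), $k(z)$ is contained in the algebraic closure $Z$ of $K$ in $E$.
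By Lemma~\ref{model}(3), the image $\sigma_E$ of $\sigma$ in $\Omega^2_{E/k}$ comes from $\Omega^2_{Z/k}$.
So its rank is at most $\dim_Z\Omega^1_{Z/k}=n$.

Let $M$ be the separable closure of $k(X)$ in $E$.
Since $|J|=p$, we have $E=M(w^{1/p})$ for some $w\in M\setminus M^p$.
The kernel of
$$\rho:\Omega^1_{M/k}\otimes_ME\to\Omega^1_{E/k}$$
is spanned by $dw$.
As $\sigma$ is nondegenerate in $\Omega^2_{M/k}$, the rank of $\sigma_E$ is $2n-2$.
Therefore $2n-2\leq n$, and so $n=2$.

\medskip
\textbf{Step 3:} $F$ is smooth over $K'$.

The form $\sigma_E$ has rank two, so it determines a plane in $\Omega^1_{E/k}$.
This plane is the image of $\Omega^1_{Z/k}\otimes_ZE$, and it is contained in the image of $\rho$.
Hence $da=0$ in $\Omega^1_{E/M}$ for every $a\in Z$, which means that $Z\subset M$.
The minimal polynomial of $a\in Z$ over $k(X)$ is thus separable.
Its coefficients are algebraic over $K$, so they lie in $K'$.
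Therefore $Z/K'$ is separable.

Fix a nonzero $\tau\in\Omega^2_{K'/k}$.
It generates $\Omega^2_{Z/k}$, so $\sigma_E=c\tau$ for some $c\in Z$.
The element $\sigma-c\tau$ of $\Omega^2_{M/k}$ vanishes in $\Omega^2_{E/k}$.
Hence it is divisible by $dw$, and its square is zero.
Since $\tau^2=0$, we get
$$\sigma^2=2c\,\sigma\wedge\tau.$$
Now $\sigma^2$ generates $\omega_X$, and $\tau$ is a section of $\Omega^2_X|_F$.
So $\sigma\wedge\tau=u\sigma^2$ with $u\in H^0(F,\MO_F)=K'$, and $u\neq 0$ by the displayed equation.
It follows that $\tau$ vanishes nowhere on $F$.
Thus $\Omega^1_{F/K'}$ is locally free of rank two, which proves Step~3.

\medskip
Consequently $\overline F$ is a smooth projective surface with trivial canonical bundle.
By Noether's formula, $e(\overline F)$ is divisible by $12$.
This contradicts $e(\overline F)=4$.
\end{proof}

\begin{thm}\label{reduction}
We use Notation~\ref{setting}.
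If $(p,n)$ is $(5,2)$ or $(7,3)$, assume that $\MX/R$ carries a nondegenerate $2$-form.
Then the following hold.
\begin{enumerate}
\item A general fiber $F_0$ of $f$ is an abelian variety.
\item If $\sum_{i+j=2}h^{i,j}(X)=b_2(X)$, then every global $2$-form on $X$ restricts to zero on $F_0$.
\end{enumerate}
\end{thm}

\begin{proof}
Enlarging $R$ does not change $f$.
So (1) follows from Propositions~\ref{dichotomy}, \ref{semistable} and \ref{exceptional}.

For (2), we first show that the restriction map
$$r:H^2_{\cris}(X/W)\to H^2_{\cris}(F_0/W)$$
has rank one.
By Proposition~\ref{semistable}, there is an open set $U\subset\MB$ meeting $\MB_k$
over which $\MG$ extends to an abelian scheme acting on $g^{-1}(U)$, and over which $\nu$ extends.
We may assume that $g^{-1}(U_Q)$ is a torsor over $U_Q$.
Lift a point of $F_0$ to $x\in\MX(R)$, put $b:=g(x)\in U(R)$, and consider the orbit map
$$\varphi:\MG_b\to\MX,\qquad a\mapsto a+x.$$
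This is a morphism of smooth proper $R$-schemes.
Its generic fiber is the inclusion of a smooth fiber of $g_Q$.
So it has rank one on $H^2_{\dR}$, by Theorem~\ref{char0}(4).
By the Berthelot--Ogus comparison \cite{BO}, $\varphi_k$ has rank one on $H^2_{\cris}$.
Since $\nu\circ\varphi$ is a translate of multiplication by $N$,
the morphism $\varphi_k$ is finite and surjective onto $F_0$.
Pull-back from $F_0$ is therefore injective on $H^2_{\cris}[1/p]$, and $r$ has rank one.

Write the restriction to $F_0$ of an ample line bundle on $X$ as $L_0^{\otimes p^a}$,
with $L_0$ nonzero in $\Pic(F_0)/p$.
By Lemma~\ref{chern}, $c_1(L_0)$ is not divisible by $p$ in the free module $H^2_{\cris}(F_0/W)$.
The image of $r$ has rank one and contains $p^ac_1(L_0)$, so it is contained in $W\cdot c_1(L_0)$.

Our assumption forces equality in
$$b_2(X)\leq\dim H^2_{\cris}(X/W)/p\leq\dim H^2_{\dR}(X)\leq\sum_{i+j=2}h^{i,j}(X).$$
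This has two consequences.
First, $H^2_{\cris}(X/W)$ surjects onto $H^2_{\dR}(X)$,
so the image of $H^2_{\dR}(X)\to H^2_{\dR}(F_0)$ lies in $k\cdot c_1(L_0)$.
Second, the edge map
$$\epsilon_X:H^2_{\dR}(X)\to H^0(X,\mathcal H^2(\Omega_X^{\bullet}))\simeq H^0(X,\Omega^2_X)$$
of the conjugate spectral sequence is surjective. Here the isomorphism is the Cartier operator.
The edge map is semilinear and commutes with restriction to $F_0$.
Moreover $\epsilon_{F_0}(c_1(L_0))=0$, because $L_0$ is locally trivial.
Hence $H^0(X,\Omega^2_X)\to H^0(F_0,\Omega^2_{F_0})$ is zero.
\end{proof}

The Stein factorization cannot be omitted, even for K3 surfaces.

\begin{ex}\label{ex-insep}
Let $X$ be an ordinary K3 surface with an elliptic fibration,
such as the Kummer surface of a product of ordinary elliptic curves.
Let $L$ be the class of a fiber, and let $H$ be an ample class which is independent of $L$ in $\Pic(X)/p$.
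The deformation space of $X$ is a formal torus,
and the loci where $L$ and $H$ extend are the kernels of two characters $q_L$ and $q_H$
which are independent modulo $p$ \cite{DI}.
Take a lift $\MX$ with $q_H=1$ and with $q_L$ a primitive $p$-th root of unity.
Then $L^{\otimes p}$ extends to $\MX$, whereas $L$ does not extend over any finite extension.
So the extension of $L^{\otimes p}$ is primitive, nef and isotropic on $\MX_{\overline Q}$,
and hence it is the class of a fiber of an elliptic fibration.
By Theorem~\ref{witaszek}, it defines a fibration $g:\MX\to\MB$.
The fibers of $g_k$ have class $L^{\otimes p}$, so $[K':K]=p$ and the general fibers of $g_k$ are non-reduced.
\end{ex}

\section{Lifting two line bundles}\label{s-lift}

A fibration of a hyperk\"ahler variety $X$ need not come from the lift given in (H1).
This section provides another lift (Proposition~\ref{lift}).
By (H2) and (H3), we have $H^0(X,T_X)=0$ and
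$$h:=h^1(X,T_X)=b_2(X)-2\geq 3.$$

\begin{lem}\label{unobstructed}
The universal deformation ring $\Lambda$ of $X$ is isomorphic to $W[[t_1,\dots,t_h]]$.
\end{lem}

\begin{proof}
The ring $\Lambda$ is a quotient of $W[[t_1,\dots,t_h]]$, so it is enough to prove $\dim\Lambda[1/p]\geq h$.
Let $\MX/R$ be the lift in (H1).
It defines a $Q$-point of $\Lambda\otimes_WQ$.
Let $\widehat{\Lambda}$ be the completed local ring at that point.

Fix $m\geq 2$.
By the Bogomolov--Tian--Todorov theorem,
$\MX_Q$ has a deformation over $Q[s_1,\dots,s_h]/(s)^m$ with bijective Kodaira--Spencer map.
On a finite affine cover of $\MX$, it is given by gluing automorphisms congruent to the identity modulo $(s)$.
After multiplying the $s_i$ by a large power of $p$, these are defined over $R[s]/(s)^m$.
We obtain a homomorphism $\widehat{\Lambda}\to Q[s]/(s)^m$.
It is surjective, because the Kodaira--Spencer map is injective.
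Since $m$ is arbitrary, $\dim\widehat{\Lambda}\geq h$.
\end{proof}

\begin{prop}\label{lift}
Let $X$ be a hyperk\"ahler variety.
Let $L$ and $H$ be numerically independent line bundles on $X$, with $H$ ample.
Then $(X,L,H)$ lifts to a smooth projective scheme $\MX$ over a finite extension $R$ of $W$.
Moreover, $\MX_{\overline Q}$ is irreducible symplectic, and $\MX/R$ carries a nondegenerate $2$-form.
\end{prop}

\begin{proof}
Since $H^1(X,\MO_X)=0$ and $h^2(X,\MO_X)=1$,
the locus in the deformation space where a given line bundle extends is cut out by one equation
(cf. \cite[Proposition~1.5]{Deligne}).
By Lemma~\ref{unobstructed}, there is a quotient domain $\Lambda_0$ of $\Lambda$
with $\dim\Lambda_0\geq h-1$ over which both $L$ and $H$ extend.
As $H$ is ample, the formal family over $\Lambda_0$ comes from a smooth projective scheme.

On any fiber of this family, the sum of the Hodge numbers of degree two is at least $b_2(X)$.
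By (H2) and semicontinuity, the Hodge numbers of degree at most two are therefore constant.
So the corresponding cohomology modules are free and commute with base change.
In particular, $\sigma$ extends and (H3) holds on every fiber.
If $p\neq 0$ in $\Lambda_0$, then $\Lambda_0$ has a point with values in a finite extension $R$ of $W$,
and we conclude by Theorem~\ref{char0}(1).

Suppose that $p=0$ in $\Lambda_0$. We will derive a contradiction.
Let $\kappa$ be a separable closure of the fraction field of $\Lambda_0$,
and let $X'$ be the fiber over $\kappa$.
The Hodge filtration ${\rm Fil}^{\bullet}$ on $H^2_{\dR}(X'/\kappa)$ has graded pieces
$H^0(\Omega^2_{X'})=\kappa\sigma$, $H^1(\Omega^1_{X'})$ and $H^2(\MO_{X'})$.
By Nakayama's lemma, the Kodaira--Spencer map of the universal family remains bijective
after base change to $\Lambda_0$.
So it embeds $\Der_k(\kappa)$ as a subspace
$$\Theta\subset H^1(T_{X'}),\qquad\dim_{\kappa}\Theta=\dim\Lambda_0\geq h-1.$$

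Let $N\subset{\rm Fil}^1$ be the $\kappa$-span of the Chern classes of line bundles on $X'$,
and let $\overline N$ be its image in $H^1(\Omega^1_{X'})$.
Chern classes are horizontal for the Gauss--Manin connection.
On the graded pieces, this connection is the cup product with the Kodaira--Spencer class \cite[1.4.1]{Katz}.
Hence $\Theta$ and $\overline N$ are orthogonal for the pairing in (H3), and so $\dim\overline N\leq 1$.

If $\sigma\in N$, then contraction with $\sigma$ maps $\Theta$ injectively into $\overline N$,
because $N$ is stable under the connection.
This is impossible, since $h-1\geq 2$.
Therefore $\sigma\notin N$.
It follows that $N\to\overline N$ is injective and that $\dim N\leq 1$.

The Picard scheme of $X'$ is \'etale, so $\Pic(X')=\Pic(X'_{\overline{\kappa}})$.
We now work over $\overline{\kappa}$.
The Picard group is finitely generated of rank at least two.
By Lemma~\ref{chern}, there are two Chern classes $\alpha,\beta\in H^1(\Omega^1_{\rm cl})$
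which are independent over $\mathbb F_p$.
As $\dim N\leq 1$, the same lemma gives $\beta=\lambda\alpha$ with $\lambda\in\overline{\kappa}$.
Consider the two maps $H^1(\Omega^1_{\rm cl})\to H^1(\Omega^1)$
given by the inclusion and by the Cartier operator.
They agree on Chern classes.
The first is linear and the second is $p^{-1}$-linear.
Thus $\lambda\overline{\alpha}=\lambda^{1/p}\overline{\alpha}$,
where the image $\overline{\alpha}$ of $\alpha$ is nonzero because $N\to\overline N$ is injective.
Hence $\lambda\in\mathbb F_p$, a contradiction.
\end{proof}

\section{Main theorem: fibrations of hyperk\"ahler varieties}

We are ready to combine the preceding results.

\begin{thm}\label{main}
Let $X$ be a hyperk\"ahler variety of dimension $2n$
over an algebraically closed field of characteristic $p\geq 5$.
Let $f:X\to B$ be a fibration with $0<\dim B<2n$.
Then $\dim B=n$, a general fiber of $f$ is an abelian variety, and $\sigma$ restricts to zero on it.
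\end{thm}

\begin{proof}
Let $L$ be the pull-back of an ample line bundle on $B$, and let $H$ be ample on $X$.
Then $L^{2n}=0$ and $L\cdot H^{2n-1}>0$, so $L$ and $H$ are numerically independent.
Let $\MX/R$ be a lift as in Proposition~\ref{lift}, and let $\mathcal L$ be the extension of $L$.

The line bundle $\mathcal L_Q$ is nef, because $L^{\otimes m}\otimes H$ is ample for all $m\geq 0$
and ampleness is an open condition.
It has the same intersection numbers as $L$, so it is semi-ample by Theorem~\ref{char0}(2).
By Theorem~\ref{witaszek}, $\mathcal L$ is semi-ample.
Let $g:\MX\to\MB$ be the associated fibration.
We have $0<\dim\MB_Q<2n$, since $\mathcal L_Q$ is neither numerically trivial nor big.

The morphism $g_k$ contracts exactly the curves on which $L$ has degree zero.
Hence its Stein factorization is $f$.
We are now in the situation of Notation~\ref{setting}, and in particular $\dim B=n$.
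The hypotheses of Theorem~\ref{reduction}(1) and (2) hold by Proposition~\ref{lift} and (H2).
That theorem gives the remaining assertions.
\end{proof}

\end{document}
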